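# Rickard complexes satisfy the braid relations in all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Rouquier's conjecture that the Rickard complexes of a Kac–Moody 2-category satisfy the braid relations. It was previously known in simply-laced type. Our result holds for every Cartan matrix, every commutative ground ring and all parameters, and it holds in the homotopy category of the 2-category itself. We also lift Lusztig's braid group symmetries to the bounded homotopy category of the categorified quantum group in every symmetrizable type.

## 1. Introduction

Let $\mathcal U$ be the Kac–Moody 2-category of Khovanov–Lauda and Rouquier [KL3, R]. For each simple root $\alpha_i$ there is a *Rickard complex* $\Theta_i1_\lambda$, with $F_i^{(\lambda_i+r)}E_i^{(r)}1_\lambda$ in cohomological degree $r$. It acts invertibly on the homotopy category of every integrable 2-representation [CR, R]. Rouquier conjectured that these equivalences satisfy the braid relations [R, Conjecture 5.19].

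### Previous results

- Cautis and Kamnitzer [CK] proved the braid relations on integrable 2-representations in simply-laced type. To our knowledge, the relations of length 4 and 6 have remained open.
- Vera [V1] proved that the simple 2-representations of $\mathfrak{sl}_2$ detect homotopy equivalences in $\mathcal U(\mathfrak{sl}_2)$, and deduced that $\Theta$ is invertible there.
- In simply-laced type, Lusztig's automorphisms of the quantum group were lifted to 2-functors by Abram, Lamberto-Egan, Lauda and Rose [ALLR]. McNamara [Mc2] studied these lifts as conjugation by $\Theta_i$.
- Also in simply-laced type, Halacheva, Licata, Losev and Yacobi [HLLY] proved that $\Theta_{w_0}$ is t-exact up to shift on isotypic categorifications.
- In all symmetrizable types, Kashiwara–Kim–Oh–Park [KKOP] and Murata [Mu] constructed reflection functors between subcategories of quiver Hecke modules, and Murata proved braid relations for them. These functors concern one half of the quantum group. The categorification of the braid symmetry on the homotopy category of all of $\mathcal U$ is described in [Mu, §1.1] as a major open problem.

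### New results

**Theorem A.** *Let $\mathcal U$ be the 2-category attached to any generalized Cartan matrix, over any commutative ring, with any parameters as in §2. Let $i\ne j$, and suppose $s_is_j$ has finite order $m$. For every weight $\lambda$ there is a homotopy equivalence of complexes of 1-morphisms of $\mathcal U$*
$$\underbrace{\Theta_i\Theta_j\Theta_i\cdots}_{m}1_\lambda\ \simeq\ \underbrace{\Theta_j\Theta_i\Theta_j\cdots}_{m}1_\lambda .$$
*It has degree zero when $\mathcal U$ is graded. In particular, the braid relations hold on every integrable 2-representation.*

Thus $\Theta_w$ is well defined up to homotopy for $w$ in the Weyl group $W$. In the next two theorems the Cartan matrix is symmetrizable, the ground ring is any field, and the parameters are homogeneous.

**Theorem B.** *There are triangulated autoequivalences $T_i$ of the 2-category $K^b(\mathcal U)$ with $\Theta_iX\simeq T_i(X)\Theta_i$, naturally in $X$. They satisfy the braid relations up to isomorphism and categorify Lusztig's automorphisms $T'_{i,-1}$.*

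**Theorem C.**

1. *If $w\alpha_j=\alpha_k$, then $\Theta_wF_j1_\lambda\simeq F_k\Theta_w1_\lambda$ up to a grading shift.*
2. *In finite type, let $\mathcal C$ be an abelian 2-representation with finitely many weights, whose objects have finite length. Suppose that every nonzero object killed by all $E_l$ has weight $\Lambda$. Then $\Theta_{w_0}[\operatorname{ht}(\Lambda-\mu)]:D^b(\mathcal C_\mu)\to D^b(\mathcal C_{w_0\mu})$ is t-exact.*

We do not address higher coherences among the braid isomorphisms.

### Method

We start from Vera's idea that a complex in a Krull–Schmidt 2-category is controlled by its images in large integrable 2-representations. Section 3 establishes a version of this in all symmetrizable types. It lets us conjugate by $\Theta_i$ while computing morphisms in $\mathcal U$ itself, where we have orthogonality relations that fail in integrable quotients.

Sections 4–7 use these relations to show that the two sides of a braid relation conjugate each $F_l$ in the same way. Sections 8 and 9 deduce that the two sides agree in integrable quotients, and hence in $\mathcal U$. No computation specific to $B_2$ or $G_2$ is needed.

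## 2. Conventions and quoted results

Fix a generalized Cartan matrix $(a_{ij})_{i,j\in I}$ with $I$ finite, and a root datum with independent simple roots and independent simple coroots. Write $\lambda_i=\langle\alpha_i^\vee,\lambda\rangle$. The parameters are polynomials over a commutative ring $\Bbbk$,
$$Q_{ij}(u,v)=Q_{ji}(v,u)=t_{ij}u^{-a_{ij}}+t_{ji}v^{-a_{ji}}+\sum_{0\le r<-a_{ij},\ 0\le s<-a_{ji}}t_{ij}^{rs}u^rv^s\qquad(i\neq j),$$
with $t_{ij}\in\Bbbk^\times$. When $a_{ij}=0$, $Q_{ij}$ is instead a single unit.

The additive, idempotent complete 2-category $\mathcal U$ is generated by 1-morphisms $E_i,F_i$ and the following 2-morphisms:

- dots $x:F_i\to F_i$ and crossings $\tau_{ij}:F_iF_j\to F_jF_i$, satisfying the quiver Hecke relations;
- the unit $\eta:1\to F_iE_i$ and counit $\varepsilon:E_iF_i\to1$ of an adjunction.

Dots and crossings on the $E$'s are the mates of those on the $F$'s. Put
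$$\sigma_{ij}=(\varepsilon F_jE_i)(E_i\tau_{ji}E_i)(E_iF_j\eta):E_iF_j\to F_jE_i .$$
This map is required to be invertible for $i\ne j$. Together with dotted caps or cups, $\sigma_{ii}$ is required to give an isomorphism
$$E_iF_i1_\lambda\cong F_iE_i1_\lambda\oplus1_\lambda^{\oplus\lambda_i}\quad\text{or}\quad E_iF_i1_\lambda\oplus 1_\lambda^{\oplus-\lambda_i}\cong F_iE_i1_\lambda,$$
according to the sign of $\lambda_i$. Hence every 1-morphism is a summand of a sum of products of the form ($F$-word)($E$-word).

The divided power $F_i^{(c)}$ is the quotient of $F_i^c$ by the images of all crossings. It is a direct summand of $F_i^c$, and is zero for $c<0$. The same applies to $E_i^{(c)}$. The differential of $\Theta_i$ inserts $\eta$ in the middle and projects to divided powers.

We work in two graded settings. In both, $d_i=(\alpha_i,\alpha_i)/2$, a dot on $F_i$ has degree $2d_i$, and $\deg\tau_{ij}=-(\alpha_i,\alpha_j)$.

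- **(F)** The Cartan matrix is symmetrizable, $\Bbbk=\Bbbk_0$ is a field, and the $Q_{ij}$ are homogeneous.
- **(Z)** $I=\{i,j\}$ has finite type and $\Bbbk$ is the universal parameter ring. Thus $\Bbbk_0$ is the Laurent polynomial ring over $\mathbb Z$ on the unit parameters, and $\Bbbk=\Bbbk_0[t_{ij}^{rs}]$. We grade $\Bbbk$ so that $Q_{ij}$ is homogeneous. Each $t_{ij}^{rs}$ then has positive degree, because $\min(-a_{ij},-a_{ji})\le1$.

We write $\operatorname{Hom}$ for degree-zero maps and $\operatorname{HOM}$ for the graded space of all maps. The shifts are $(qV)_d=V_{d-1}$ and $X[1]^r=X^{r+1}$. Divided powers are normalized so that $F_i^c\to F_i^{(c)}$ has degree $-d_i\binom c2$, and the degree $r$ term of $\Theta_i$ carries the shift $q^{-d_ir}$.

We usually omit grading shifts. The notation $X\doteq Y$ means isomorphism up to a grading shift, which may depend on the weight. **Cohomological shifts are never omitted.**

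We use the following known results.

**(Q1) Adjunction and spanning** [B], [KL3, Proposition 3.11], [BE, §8]. The 1-morphisms $E_i,F_i$ are biadjoint up to shift. The cup and cap of $F_iE_i1_\lambda$ have degree $d_i(1+\lambda_i)$, and those of $E_iF_i1_\lambda$ have degree $d_i(1-\lambda_i)$. Given two words, choose one reduced diagram for each matching of their endpoints. These diagrams, decorated with dots and with monomials in bubbles of positive degree, span $\operatorname{HOM}$ over $\Bbbk$.

In particular, $\operatorname{HOM}$ spaces are bounded below and are finitely generated over $\Bbbk_0$ in each degree. In setting (F), $\mathcal U$ is Krull–Schmidt.

**(Q2) Nondegeneracy** [W, Theorem A]. In setting (F), let $\mathcal R$ be the monoidal quiver Hecke category on the $F_l$. For $F$-words $P,P'$,
$$\operatorname{HOM}_{\mathcal U}(P1_\lambda,P'1_\lambda)=\operatorname{HOM}_{\mathcal R}(P,P')\otimes\Pi ,$$
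where $\Pi=\operatorname{END}(1_\lambda)$ is a polynomial ring on generators of positive degree.

Webster assumes that the $d_i$ are invertible, but the statement follows for every field. Over the universal ring for homogeneous parameters, the spanning set in (Q1) is independent, because it is independent over the fraction field. A basis remains a basis after base change.

**(Q3) Quiver Hecke algebras** [KL1, KL2, KL3]. In setting (F) we use the basis theorem for $\mathcal R$ and its standard consequences: exactness of convolution, the shuffle lemma and the Mackey filtration. The pairing $\dim_q\operatorname{HOM}$ on the Grothendieck group of projective $\mathcal R$-modules is nondegenerate. The classes of $E_i,F_i$ in $K_0(\mathcal U)$ satisfy the relations of Lusztig's algebra $\dot U$.

**(Q4) Rank one** [La]; see also [V1, §3.2]. For $\mathfrak{sl}_2$ over a field, the 1-morphisms $E^{(r)}F^{(c)}1_\lambda$ with $k=c-r-\lambda\ge0$ have $\operatorname{End}=\Bbbk$ and are pairwise non-isomorphic up to shift. Moreover,
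$$F^{(c)}E^{(r)}1_\lambda\cong\bigoplus_p\begin{bmatrix}k\\p\end{bmatrix}E^{(r-p)}F^{(c-p)}1_\lambda ,$$
where the multiplicities are balanced quantum binomial coefficients.

**(Q5) One Rickard complex.** The complex $\Theta_i$ acts by an equivalence on $K^b(\mathcal V)$ for every idempotent complete integrable 2-representation $\mathcal V$ [R, Theorem 5.18]. Over a field, $\Theta_iE_i\doteq F_i\Theta_i[1]$ in the homotopy category of $\mathcal U$ [V1, Theorem 1.3]. (That paper uses the opposite convention for $[1]$.)

**(Q6) Decategorified braid relations** [Lu, §5.2 and 39.4.3], [CKM, §6.1]. On integrable modules, $\sum_r(-q^{d_i})^{-r}F_i^{(\lambda_i+r)}E_i^{(r)}1_\lambda$ is Lusztig's operator $T'_{i,-1}$. These operators satisfy the braid relations.

## 3. Detection by integrable 2-representations

This section applies in both settings. It extends the faithfulness principle of [V1]; compare also the inverse limit description of $\mathcal U(\mathfrak{sl}_2)$ in [BL].

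Let $J_N$ be the ideal of $\mathcal U1_\lambda$ spanned by the 2-morphisms that factor through some $ZE_l^N1_\lambda$ or $ZF_l^N1_\lambda$. Let $\mathcal V_N=\mathcal V_N(\lambda)$ be the idempotent completion of $\mathcal U1_\lambda/J_N$. It is a 2-representation under left multiplication.

**Lemma 3.1.**

1. *$\mathcal V_N$ is integrable. In finite type, only finitely many products ($F$-word)($E$-word)$1_\lambda$ are nonzero in $\mathcal V_N$.*
2. *For fixed $X,Y$, the map $\operatorname{Hom}_{\mathcal U}(X,Y)\to\operatorname{Hom}_{\mathcal V_N}(X,Y)$ is bijective for $N\gg0$.*

*Proof.* (1) The $\mathbb Q(q)$-linear module
$$V=\dot U1_\lambda\Big/\sum_l\big(\dot UE_l^N1_\lambda+\dot UF_l^N1_\lambda\big)$$
is integrable, and it is finite-dimensional in finite type [Lu, §§3.5, 23.3]. It suffices to show that a word $X$ which vanishes in $V$ vanishes in $\mathcal V_N$.

In setting (F), $V$ maps to $K_0(\mathcal V_N)\otimes\mathbb Q(q)$. So $[X]=0$, and $X=0$ by Krull–Schmidt. In setting (Z), the field case shows that $\operatorname{END}_{\mathcal V_N}(X)$ vanishes modulo $\mathfrak m+\Bbbk_{>0}$ for every maximal ideal $\mathfrak m\subset\Bbbk_0$. Nakayama's lemma, applied in the lowest nonzero degree, shows that it is zero.

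(2) We may assume that $X,Y$ are words, provided we treat every fixed degree. By adjunction, a composite $X\to ZE_l^N\to Y$ can be rewritten as
$$X\xrightarrow{\text{cups}}XF_l^NE_l^N\xrightarrow{\ gE_l^N\ }YF_l^NE_l^N\xrightarrow{\text{caps}}Y .$$
The cups and caps have total degree $2d_lN(N+\lambda_l)$.

Consider a reduced diagram $XF_l^N\to YF_l^N$. Crossings among the strands joining the two blocks $F_l^N$ contribute at least $-d_lN(N-1)$ to its degree. The number of other strands is bounded, and their crossings, cups and caps contribute $O(N)$. By (Q1), a nonzero composite therefore has degree at least $d_lN^2-O(N)$, independently of $Z$. The same estimate holds for $ZF_l^N$. ∎

Define a 2-category $\widehat{\mathcal U}$ as follows. A 1-morphism $\lambda\to\mu$ is a formal countable sum $\bigoplus_aX_a$ of 1-morphisms of $\mathcal U$ such that, for every $N$, almost all $X_a$ vanish in $\mathcal V_N(\lambda)$. A 2-morphism is an arbitrary matrix of degree-zero 2-morphisms.

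By Lemma 3.1(2), each entry of a product of such matrices is a finite sum. Horizontal composition is $(\bigoplus X_a)(\bigoplus Y_b)=\bigoplus X_aY_b$. This is an allowed sum: in $\mathcal V_N$ almost all $Y_b$ vanish, and by integrability each remaining $Y_b$ is killed by almost all $X_a$.

Let $\widehat{\mathcal K}$ be the homotopy 2-category of those complexes in $\widehat{\mathcal U}$ which are bounded in every $\mathcal V_N$. Its morphism categories are triangulated, and it contains $K^b(\mathcal U)$ and all products of the $\Theta_i$. Between complexes with terms in $\mathcal U$, chain maps and homotopies are the ordinary ones.

**Proposition 3.2.**

1. *A morphism in $\widehat{\mathcal K}$ is invertible if its image in every $K^b(\mathcal V_N)$ is invertible.*
2. *Each $\Theta_i$ is invertible in $\widehat{\mathcal K}$. Its inverse is its termwise right adjoint.*
3. *If $C\in\widehat{\mathcal K}(\lambda,\lambda)$ is isomorphic to $1_\lambda$ in $K^b(\mathcal V_N)$ for all large $N$, then $C\cong1_\lambda$.*

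*Proof.* By Lemma 3.1(2), each Hom complex is the inverse limit of the corresponding Hom complexes in the $\mathcal V_N$. The transition maps are surjective, so the Milnor exact sequence applies.

(1) The endomorphism complex of the cone is a limit of such a tower of acyclic complexes. It is therefore acyclic, and the cone is contractible.

(2) The termwise adjoint belongs to $\widehat{\mathcal K}$. The unit and counit are invertible by (1) and (Q5).

(3) By (Q1) and (Q2), $\operatorname{End}(1_\lambda)=\Bbbk_0$ in $\mathcal U$; in setting (Z), specialize to the fraction field of $\Bbbk_0$ to see this. The same then holds in $\mathcal V_N$ for large $N$. For such $N$, the $\Bbbk_0$-module $\operatorname{Hom}_{K^b(\mathcal V_N)}(1_\lambda,C)$ is free of rank one, and its generators are the isomorphisms. So the transition maps are bijective. A compatible family of generators lifts to $\widehat{\mathcal K}$ by the Milnor sequence, and (1) applies. ∎

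Put $T_i(X)=\Theta_iX\Theta_i^{-1}$. This is a triangulated autoequivalence of $\widehat{\mathcal K}$ which preserves products and adjoints.

**In §§4–8 we work in setting (F).** By (Q5) and adjunction,
$$T_i(E_i)\doteq F_i[1],\qquad T_i(F_i)\doteq E_i[-1].\tag{3.1}$$

## 4. Shifted Rickard complexes

Write $E=E_i$ and $F=F_i$. For $k\ge0$, let $\Theta^{(k)}1_\lambda$ be the complex with terms $G_r=F^{(\lambda_i+k+r)}E^{(r)}1_\lambda$ and differential induced by $\eta$. Thus $\Theta^{(0)}=\Theta_i$. Such complexes are studied for singular Soergel bimodules in [HRW]. We need the following statement in $\mathcal U$, in any characteristic.

**Lemma 4.1.** *$\Theta^{(k)}1_\lambda$ is contractible for $k>0$.*

*Proof.* It suffices to work in $\mathcal U(\mathfrak{sl}_2)$. Put $c_r=\lambda+k+r$. Let $\delta_l:G_r\to G_{r+1}$ insert a cup carrying $l$ dots. The differential is $\delta_0$, and
$$\deg\delta_l=(1+\lambda+2r)+2l-c_r-r=1-k+2l .$$

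For a symmetric polynomial $f(x_1,x_2)$ we have $f=\pm(\tau x_1f-x_2f\tau)$ on $F^2$. Apply this to two nested cups, and slide the last $\tau$ around to $E^2$. Both terms then vanish on projection to $F^{(2)}E^{(2)}$. Hence the $\delta_l$ anticommute and square to zero.

Fix a nonzero $B=E^{(s)}F^{(c_s)}1_\lambda$. Let $H_r$ be $\operatorname{HOM}(B,G_r)$ modulo the radical of the category. By (Q4), $H_{s+p}$ has graded dimension $\begin{bmatrix}k\\p\end{bmatrix}$. So $H=\bigoplus_rH_r$ has dimension $2^k$.

We claim that the $\delta_l$ generate $H$ from the line $H_s$. For $r>s$, every matching from $E^sF^{c_s}$ to $F^{c_r}E^r$ contains a cup. Choose its reduced diagram with the cups nested in the middle, followed only by crossings among the $F$'s and crossings among the $E$'s. By (Q1), all maps are then sums of maps
$$g\circ(F^{c_r-1}\eta E^{r-1})\circ h,$$
where $g$ lies in the tensor product of the two nil-Hecke algebras. After projection to $G_r$ we may replace $g$ by a polynomial. Dots which are not on the displayed cup can be absorbed in $h$. Thus $H_r=\sum_l\delta_lH_{r-1}$, proving the claim.

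The line $H_s$ lies in degree $0$, and $H_{s+1}$ lies in degrees at most $k-1$. So $\delta_lH_s=0$ for $l\ge k$. Therefore $H$ is a quotient of the exterior algebra on $\delta_0,\dots,\delta_{k-1}$, and by dimension it is the whole exterior algebra. In particular, $(H,\delta_0)$ is exact.

This holds for every $B$, so the complex is contractible modulo the radical. It is bounded below. Its first differential is split injective modulo the radical, hence split injective. Split it off and repeat. Each degree is affected only finitely many times, so the complex is contractible. ∎

## 5. Some quiver Hecke modules

An $\mathcal R$-module is a graded contravariant linear functor on $\mathcal R$. We identify a word $P$ with the projective module it represents, so that $M(P)=\operatorname{HOM}(P,M)$. We call $P$ a *word of $M$* if $M(P)\neq0$. Convolution is written as juxtaposition.

Fix $j\ne i$, and put $n=-a_{ij}$, $Q=Q_{ij}$ and $t=q^{2d_i}$. Define
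$$M_a=\text{the largest quotient of }F^{(a)}F_j\text{ having no word that ends in }F .$$
Thus $M_0=F_j$, and the only possible word of $M_a$ is $F^aF_j$. For any module $M$, define $\partial M$ by $(\partial M)(P)=M(FP)$.

The $M_a$ categorify divided powers of the adjoint action. They are studied in [V2], following [KK]. We prove the facts that we need.

**Lemma 5.1.**

1. *$M_a=0$ for $a>n$, and $\operatorname{End}(M_a)=\Bbbk$ for $a\le n$. For $1\le a\le n$, the module $\partial M_a$ is a sum of $n-a+1$ shifts of $M_{a-1}$.*
2. *For $0\le a\le c$, let $\mu_a:F^{(a)}F_jF^{(c-a)}\to F^{(c)}F_j$ move $F_j$ to the right and then project. The images $Y_a$ form an increasing filtration of $F^{(c)}F_j$, and $\mu_a$ induces $M_aF^{(c-a)}\doteq Y_a/Y_{a-1}$.*
3. *For $0\le a\le n$ there is an exact sequence*
$$0\to M_aF\xrightarrow{\ \rho\ }FM_a\to(\text{a sum of }a+1\text{ shifts of }M_{a+1})\to0 .$$
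*The map $\rho$ is induced by the crossing $(F^aF_j)F\to F(F^aF_j)$. It spans the lowest-degree part of $\operatorname{HOM}(M_aF,FM_a)$.*

*Proof.* Put $P_s=F^sF_jF^{c-s}$. Let $\pi_s:P_s\to F^{(c)}F_j$ move $F_j$ to the right and project. By the basis theorem, $(F^{(c)}F_j)(P_s)$ is free on $\pi_s$ over $\Bbbk[x_1,\dots,x_c,y]$, where $y$ is the dot on $F_j$. Crossings of two $F$'s act on the coefficients by Demazure operators. Mixed crossings send $\pi_s$ to $\pi_{s-1}$, and $\pi_{s-1}$ to $\pi_sQ(x_s,y)$.

(1) Take $c=a$. Then $Z_a:=M_a(F^aF_j)$ is the quotient of $\Bbbk[x_1,\dots,x_a,y]$ by the smallest Demazure-stable ideal containing $Q(x_a,y)$. (For $a=0$ there is no relation.)

This ideal contains the divided differences of $Q(z,y)$ at $(x_a)$, $(x_{a-1},x_a)$, …, $(x_1,\dots,x_a)$. By Newton interpolation, these generate the same ideal as the coefficients of the remainder of $Q(z,y)$ modulo $\prod_s(z-x_s)$. Those coefficients are symmetric, so the ideal they generate is Demazure-stable. Hence $Z_a$ is defined by the condition that $\prod_s(z-x_s)$ divides $Q(z,y)$.

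Write $Z_{a-1}$ in the variables $x_2,\dots,x_a$. Then
$$Z_a=Z_{a-1}[x_1]/(Q'(x_1)),\qquad Q'(z)=Q(z,y)\Big/\prod_{s\ge2}(z-x_s).$$
The polynomial $Q'$ has degree $n-a+1$ and invertible leading coefficient. The basis $1,x_1,\dots,x_1^{n-a}$ gives the assertions on vanishing and on $\partial M_a$. The generator of $M_a$ spans the degree-zero part of $Z_a$, which gives $\operatorname{End}(M_a)=\Bbbk$. We also obtain the Hilbert series
$$h_a:=\dim_qZ_a=h_0\prod_{l=0}^{a-1}\frac{1-t^{n-l}}{1-t}.$$

(2) The submodule $Y_a$ is generated by $\pi_a$, and it contains the whole value at $P_s$ for $s\le a$. So $\mu_a$ induces a surjection $M_aF^{(c-a)}\to Y_a/Y_{a-1}$.

Compare Hilbert series at $P_s$, with $\pi_s$ placed in degree zero. By the shuffle lemma, the source contributes
$$\frac{h_0}{(1-t)^c}\cdot t^{n(s-a)}\binom sa_{t^{-1}}\prod_{l=0}^{a-1}(1-t^{n-l}),$$
where $\binom sa_{t^{-1}}$ is the ordinary Gaussian polynomial. When $t^{-1}$ is a prime power, the expression after the dot is the proportion of $s\times n$ matrices over $\mathbb F_{t^{-1}}$ that have rank $a$. So the contributions sum to $h_0/(1-t)^c$, which is the series of $(F^{(c)}F_j)(P_s)$. All the surjections are therefore isomorphisms.

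(3) The only word of $FM_a$ that ends in $F$ is $F^aF_jF$. By the Mackey filtration, the stated crossing identifies the restriction of $FM_a$ to this word with $M_a\boxtimes F$. Frobenius reciprocity gives $\rho$, and identifies $\operatorname{HOM}(M_aF,FM_a)$ with $\operatorname{END}(M_a\boxtimes F)$. Evaluation at the generator embeds the latter in $Z_a[x]$. This proves the assertion about the lowest degree.

The cokernel of $\rho$ is the largest quotient of $FF^{(a)}F_j$ with no word ending in $F$. Since $FF^{(a)}$ is a sum of $a+1$ shifts of $F^{(a+1)}$, the cokernel is as stated.

The map $\rho$ is bijective at $F^aF_jF$. At the other word $F^{a+1}F_j$, the Hilbert series of its source, target and cokernel are
$$(1+t^{-1}+\dots+t^{-a})\,\frac{h_a}{1-t}$$
multiplied by $t^{n-a}$, $1$ and $1-t^{n-a}$ respectively. So $\rho$ is injective. ∎

Part (2) with $c=a$ shows by induction that $M_a$ has a finite resolution by finitely generated projectives. For a possibly empty sequence $\mathbf a=(a_1,\dots,a_p)$ with $0\le a_s\le n$, write $M_{\mathbf a}=M_{a_1}\cdots M_{a_p}$.

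**Lemma 5.2.** *Every word in $F,F_j$ has a finite filtration whose subquotients are grading shifts of modules $M_{\mathbf a}F^k$.*

*Proof.* The class of modules with such a filtration contains the empty word. It is stable under left multiplication by each $M_a$, in particular by $F_j=M_0$. By Lemma 5.1(3), $FM_{a_1}Y$ is an extension of a sum of shifts of $M_{a_1+1}Y$ by $M_{a_1}FY$. Induction on the length of $\mathbf a$ shows that the class is also stable under left multiplication by $F$. ∎

The left–right symmetry of $\mathcal R$ gives quotients $M'_a$ of $F_jF^{(a)}$, maps $\rho':FM'_a\to M'_aF$, and mirror versions of both lemmas.

## 6. Conjugation by one Rickard complex

We also use modules over the morphism categories of $\mathcal U$. Left or right multiplication by a 1-morphism extends to an exact functor on these modules, given by precomposition with an adjoint.

Extend $P\mapsto P1_\lambda$ to a right exact functor $M\mapsto M1_\lambda$ on $\mathcal R$-modules. Let $P,P'$ be $F$-words, and let $P'^*$ be the $E$-word adjoint to $P'$. By (Q2),
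$$(M1_\lambda)(PP'^*)\doteq(MP')(P)\otimes\Pi .\tag{6.1}$$
Every 1-morphism is a summand of a sum of such $PP'^*$, so $M\mapsto M1_\lambda$ is exact. We drop $1_\lambda$ from the notation. We identify a module that has a finite resolution by finitely generated projectives with the corresponding object of $K^b(\mathcal U)$.

**Proposition 6.1.** $T_i(F_j)\doteq M_n$.

*Proof.* Use $\sigma_{ij}$ to identify the degree $r$ term of $\Theta_iF_j1_\lambda$ with $F^{(c)}F_jE^{(r)}1_\lambda$, where $c=\lambda_i+n+r$. This respects divided powers, because an $F_j$-strand slides through a crossing of two $i$-strands.

Filter this term by the submodules $Y_aE^{(r)}$ from Lemma 5.1(2), with $Y_a=Y_c$ for $a>c$. The zigzag identity gives
$$(\tau_{ji}E)\circ(F_j\eta)=(F\sigma_{ij})\circ(\eta F_j).$$
So moving $F_j$ to the right commutes with inserting a cup. Hence the maps $\mu_aE^{(r)}$ commute with the differentials of $F^{(a)}F_j\Theta^{(n-a)}$ and $\Theta_iF_j$. We obtain a filtration of $\Theta_iF_j$ by subcomplexes of modules, with subquotients
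$$M_a\Theta^{(n-a)},\qquad 0\le a\le n .$$
By Lemma 4.1, these are contractible for $a<n$.

Let $A\to M_n$ be a finite projective resolution. We now have surjections of complexes
$$\Theta_iF_j\twoheadrightarrow M_n\Theta_i\twoheadleftarrow A\Theta_i .$$
Each kernel has a finite filtration with contractible subquotients. For the second, this holds because the kernel of $A\to M_n$ is bounded and acyclic, so it is filtered by cones of identity maps.

For any complex $P$ of projectives, the Hom complex $\operatorname{Hom}^\bullet(P,-)$ is an exact functor and sends contractible complexes to acyclic ones. So both surjections induce bijections on homotopy classes of maps from $P$. Both $\Theta_iF_j$ and $A\Theta_i$ are complexes of projectives, so they are homotopy equivalent by Yoneda's lemma. ∎

**Lemma 6.2.** *For $1\le a\le n$, the mate $\hat\rho$ of $\rho$ fits into an exact sequence*
$$0\to\partial M_a\xrightarrow{\ \iota\ }EM_a\xrightarrow{\ \hat\rho\ }M_aE\to0 .$$
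*It spans the lowest-degree part of $\operatorname{HOM}(EM_a,M_aE)$.*

*Proof.* The last assertion follows from adjunction, (Q2) and Lemma 5.1(3).

Write $M=M_a$, and let $\iota$ be adjoint to the natural map $F\,\partial M\to M$. Under (6.1), its value at $PP'^*$ is given by the natural map $(\partial M)P'\to\partial(MP')$. This is the first step of a Mackey filtration. Hence $\iota$ is injective, and it is bijective on $F$-words.

For every $F$-word $P$ we have
$$(ME)(P)\doteq M(PF)=0 .\tag{6.2}$$
As $\partial M$ is generated by its values on $F$-words, it follows that $\hat\rho\iota=0$.

The map $\hat\rho$ is induced by the composite $E(F^aF_j)\to(F^aF_j)E$ of the maps $\sigma$. By the defining isomorphisms of $\mathcal U$, the cokernel of this composite is a quotient of a sum of $F$-words. The same is then true of $\operatorname{coker}\hat\rho$, which is therefore zero by (6.2).

Finally, the class $[EM]-[ME]-[\partial M]$ is a $\mathbb Q(q)$-linear combination of classes of $F$-words, by the commutation relations in $\dot U$. We have just seen that it pairs to zero with every $F$-word. By (Q2) and (Q3), it is zero. So the Hilbert series add up at every 1-morphism, and the sequence is exact in the middle. ∎

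**Proposition 6.3.** $T_i(M'_b)\doteq M_{n-b}$ *for* $0\le b\le n$.

*Proof.* The case $b=0$ is Proposition 6.1. Suppose the result holds for some $b<n$, and put $a=n-b$. By (3.1), $T_i$ sends $\rho':FM'_b\to M'_bF$ to a map
$$EM_a[-1]\to M_aE[-1].$$
Since $T_i$ is an equivalence, this map spans the lowest-degree part of its $\operatorname{HOM}$ space. By Lemma 6.2, it is a nonzero multiple of $\hat\rho[-1]$, so its cone is $\partial M_a$.

On the other hand, its cone is a sum of shifts of $T_i(M'_{b+1})$, by the mirror of Lemma 5.1(3). Thus $T_i(M'_{b+1})$ is an indecomposable summand of a sum of grading shifts of $M_{a-1}$. Since $\operatorname{End}(M_{a-1})=\Bbbk$, it is one of these shifts. ∎

## 7. Iterated conjugation

In this section, words are words in $F_i,F_j$. The *content* of a word is the sum of the corresponding simple roots. Thick subcategories are understood to be closed under grading shifts, and the source weight is arbitrary.

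Let $\mathcal N_\beta\subset K^b(\mathcal U)$ be the thick subcategory generated by the words of content $\beta$. Let $\mathcal A_\beta$ and $\mathcal A'_\beta$ be its thick subcategories generated by the products $M_{\mathbf a}$ and $M'_{\mathbf a}$ respectively. By Proposition 6.3,
$$T_i:\mathcal A'_\beta\xrightarrow{\ \sim\ }\mathcal A_{s_i\beta}.$$
This is a derived analogue of the reflection functors of [KKOP, Mu]. In simply-laced type, compare [Mc2].

Write $Y\perp X$ if $\operatorname{HOM}(Y,X[s])=0$ for all $s$. For nonzero $X\in\mathcal N_\beta$, put
$$\inf X=\min\{s:\operatorname{HOM}(P,X[s])\ne0\text{ for some word }P\}.$$

**Lemma 7.1.** *Let $X\in\mathcal N_\beta$.*

1. *$X\in\mathcal A_\beta$ if and only if $P\perp X$ for all words $P$ ending in $F_i$. Likewise, $X\in\mathcal A'_\beta$ if and only if $P\perp X$ for all words $P$ beginning with $F_i$.*
2. *If $0\neq X\in\mathcal A'_\beta$, then $\inf T_iX=\inf X$.*

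*Proof.* (1) Let $\mathcal B$ be the thick subcategory generated by the words ending in $F_i$. The shuffle lemma gives $\mathcal B\perp\mathcal A_\beta$. So the objects $Y$ which fit into a triangle $B\to Y\to A\to B[1]$, with $B\in\mathcal B$ and $A\in\mathcal A_\beta$, form a triangulated subcategory. It contains every word by Lemma 5.2. Hence $X$ is a retract of such a $Y$.

If $\mathcal B\perp X$, the retraction $Y\to X$ factors through $A$. Then $X$ is a summand of $A$. The second statement is the mirror image of the first.

(2) For nonzero $Y\in\mathcal A_{s_i\beta}$, we claim that $\inf Y$ is the least $s$ such that some $\operatorname{HOM}(M_{\mathbf a},Y[s])$ is nonzero. One inequality holds because $M_{\mathbf a}$ is a complex of summands of sums of words, placed in degrees $\le0$. The other follows from Lemma 5.2, because $M_{\mathbf a}F_i^k\perp Y$ for $k>0$.

The mirror statement computes $\inf X$ using the $M'_{\mathbf a}$. By Proposition 6.3, $T_i$ matches the two families of test objects with no cohomological shift. ∎

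Let $\omega_{ij}=-\omega_{ji}$ be the alternating form on $\mathbb Z\alpha_i\oplus\mathbb Z\alpha_j$ with $\omega_{ij}(\alpha_i,\alpha_j)=1$. Call $X\in\mathcal N_\beta$ *$(i,j)$-semistable* if $PP'\perp X$ for all words $P,P'$ such that the content $\gamma$ of $P$ satisfies $\omega_{ij}(\gamma,\beta)>0$. This is a version for complexes of semicuspidality [Mc1, TW].

**Lemma 7.2.** *Let $0\ne X\in\mathcal N_\beta$ be $(i,j)$-semistable, and suppose $\omega_{ij}(\alpha_i,\beta)>0$. Then $T_iX$ lies in $\mathcal N_{s_i\beta}$, is $(j,i)$-semistable, and satisfies $\inf T_iX=\inf X$.*

*Proof.* Taking $P=F_i$ in the definition shows that $X\in\mathcal A'_\beta$. So $T_iX\in\mathcal A_{\beta'}$, where $\beta'=s_i\beta$, and $\inf$ is preserved.

Let $P$ have content $\gamma$ with $\omega_{ji}(\gamma,\beta')>0$. We must show that $PP'\perp T_iX$. Apply Lemma 5.2 first to $P$, and then to each resulting word $F_i^kP'$. It suffices to show that
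$$M_{\mathbf a}M_{\mathbf b}F_i^l\perp T_iX$$
whenever $M_{\mathbf a}$ has content $\gamma'=\gamma-k\alpha_i$ with $k\ge0$.

For $l>0$ this follows from Lemma 7.1(1). For $l=0$, apply $T_i^{-1}$. The object $T_i^{-1}(M_{\mathbf a})$ lies in $\mathcal N_{s_i\gamma'}$, and $T_i^{-1}(M_{\mathbf b})$ lies in $\mathcal N_{\beta-s_i\gamma'}$. Moreover,
$$\omega_{ij}(s_i\gamma',\beta)=\omega_{ji}(\gamma',\beta')=\omega_{ji}(\gamma,\beta')+k\,\omega_{ij}(\alpha_i,\beta)>0 .$$
The required orthogonality follows from the semistability of $X$. ∎

**Proposition 7.3.** *Suppose $s_is_j$ has order $m<\infty$, and let $(i_1,i_2,i_3,\dots)=(i,j,i,\dots)$. Then*
$$T_{i_{m-1}}\cdots T_{i_1}(F_j)\doteq F_{i_m}.$$

*Proof.* Put $X_p=T_{i_p}\cdots T_{i_1}(F_j)$ and $\beta_p=s_{i_p}\cdots s_{i_1}\alpha_j$. For $p\le m-2$, the root $\beta_p$ is positive and differs from $\alpha_{i_{p+1}}$. Also $\beta_{m-1}=\alpha_{i_m}$.

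The object $X_0=F_j$ is $(i,j)$-semistable and has $\inf X_0=0$. Apply Lemma 7.2 repeatedly, exchanging $i$ and $j$ at each step. We find that $X=X_{m-1}$ lies in $\mathcal N_{\alpha_{i_m}}$ and has $\inf X=0$.

Represent $X$ by a bounded complex of sums of shifts of $F_{i_m}$ whose differential lies in the radical. Let $a\le b$ be its extreme degrees. Choose a homogeneous map $X^a\to X^b$ with an invertible component. It defines a chain map $X\to X[b-a]$. This map is not null-homotopic, because null-homotopic maps have all their components in the radical.

But $X$ is the image of $F_j$ under an equivalence, so $\operatorname{HOM}(X,X[s])=0$ for $s\ne0$. Hence $a=b$. Since $\operatorname{End}(X)=\Bbbk$, there is only one summand. Since $\inf X=0$, it lies in degree zero. ∎

Put $k=i_m$ and $T_{\mathbf u}=T_{i_{m-1}}\cdots T_{i_1}$. Taking adjoints gives $T_{\mathbf u}(E_j)\doteq E_k$. Conjugation by the two sides of the braid relation gives $T_{\mathbf u}T_j$ and $T_kT_{\mathbf u}$. By (3.1),
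$$T_{\mathbf u}T_j(F_j)\doteq E_k[-1]\doteq T_kT_{\mathbf u}(F_j).\tag{7.1}$$
Exchanging $i$ and $j$ shows that the two sides also agree on $F_i$, up to a grading shift.

## 8. The braid relation over a field

The next two lemmas adapt the highest weight arguments of [CR] and [HLLY]. Call an object of a single weight *highest* if it is killed by every $E_l$.

**Lemma 8.1.** *In finite type, let $M$ be a highest object of an integrable 2-representation, and let $\mathbf w,\mathbf w'$ be reduced words for $w_0$. Then $\Theta_{\mathbf w}M$ and $\Theta_{\mathbf w'}^{-1}\Theta_{\mathbf w}M$ are concentrated in degree zero.*

*Proof.* Let $\Lambda$ be the weight of $M$. Let $\Omega$ be the set of weights of the additive sub-2-representation generated by $M$. All its elements are $\le\Lambda$, and it is $W$-stable by (Q5).

If $s_lw>w$ and $r>0$, then
$$w\Lambda+r\alpha_l=w(\Lambda+rw^{-1}\alpha_l)\notin\Omega .$$
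The degree $r$ term of $\Theta_l1_{w\Lambda}$ and the degree $-r$ term of its adjoint both pass through this weight. So only the degree-zero term of each factor contributes. ∎

**Lemma 8.2.** *Let $\mathcal C$ be an abelian 2-representation with finitely many weights, whose objects have finite length. Let $G$ be a bounded complex of exact functors from $\mathcal C_\mu$ to an abelian category. Suppose that $G(PM)$ has cohomology only in degree zero whenever $M$ is highest, $P$ is an $F$-word and $PM$ has weight $\mu$. Then $G$ is t-exact.*

*Proof.* Let $L\in\mathcal C_\mu$ be simple. Choose an $E$-word $P^*$ of maximal length with $M=P^*L\ne0$. Then $M$ is highest. By biadjunction, $L$ is both a quotient and a subobject of grading shifts of $PM$.

Let $b$ be the largest degree in which $G$ has nonzero cohomology on some simple object $L$. By finite length, $H^{b+1}G$ vanishes on all objects. Take an exact sequence $0\to K\to PM\to L\to0$. If $b>0$, then
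$$H^bG(PM)\to H^bG(L)\to H^{b+1}G(K)$$
has zero outer terms, a contradiction. The embedding $L\hookrightarrow PM$ excludes negative degrees in the same way. ∎

Now let $I=\{i,j\}$ have finite type, and let $\mathbf w,\mathbf w'$ be the two reduced words for $w_0$. Put
$$C=\Theta_{\mathbf w'}^{-1}\Theta_{\mathbf w},\qquad G=\Theta_{\mathbf w}^{-1}\Theta_{\mathbf w'} .$$

**Proposition 8.3.** *In setting (F), $C1_\lambda\cong1_\lambda$ in $\widehat{\mathcal K}$.*

*Proof.* Fix $N$. By Lemma 3.1(1), $\mathcal V_N$ has finitely many indecomposable objects up to shift. So it is the category of finitely generated graded projective modules over an algebra which is bounded below and finite-dimensional in each degree. The simple graded modules of such an algebra are finite-dimensional.

The action of $\mathcal U$ extends to all modules by exact functors, and it preserves the category $\mathcal C$ of finite-dimensional modules. The complexes $C$ and $G$ act as mutually inverse bounded complexes of exact functors.

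By (7.1), $GF_l\doteq F_lG$ for $l=i,j$. So $G(PM)\doteq P\,G(M)$ for every $F$-word $P$. Lemmas 8.1 and 8.2 now show that $G$ is t-exact on $\mathcal C$. Hence, for every simple module $L$ and every $s\ne0$, we have in the derived category of all modules
$$\operatorname{HOM}(C1_\lambda,L[s])=\operatorname{HOM}(1_\lambda,G(L)[s])=0 .$$
The minimal complex of projectives representing $C1_\lambda$ therefore consists of a single object $X\in\mathcal V_N$ in degree zero.

Apply (Q6) to the integrable module $K_0(\mathcal V_N)\otimes\mathbb Q(q)$. It gives $[X]=[1_\lambda]$. By Krull–Schmidt, $X\cong1_\lambda$, with no grading shift. This holds for every $N$, so Proposition 3.2(3) completes the proof. ∎

## 9. Proof of Theorem A

We first prove that $C1_\lambda\cong1_\lambda$ in setting (Z). Take $N$ large enough that $\operatorname{End}_{\mathcal V_N}(1_\lambda)=\Bbbk_0$.

In $\mathcal V_N$, let $X$ be the sum of $1_\lambda$ and the finitely many nonzero terms of $C1_\lambda$. Put $A=\operatorname{End}(X)$. This algebra is finitely generated as a module over the noetherian ring $\Bbbk_0$. Through $\operatorname{Hom}(X,-)$, regard $C1_\lambda$ as a bounded complex $D$ of finitely generated projective $A$-modules, and $1_\lambda$ as a projective module $P$.

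Let $\mathfrak m\subset\Bbbk_0$ be a maximal ideal. Specialization to the field $\Bbbk/(\mathfrak m+\Bbbk_{>0})$ gives the quotient algebra
$$\bar A=A/(\mathfrak mA+J),\qquad J=(\Bbbk_{>0}\operatorname{END}(X))_0 .$$
The ideal $J$ is nilpotent, because $\operatorname{END}(X)$ is bounded below. So the kernel of $A_{\mathfrak m}\to\bar A$ lies in the Jacobson radical.

By Proposition 8.3, $D\otimes_A\bar A\simeq P\otimes_A\bar A$. A map of finitely generated projectives which is split injective, or split surjective, modulo the radical has the same property itself. We can therefore cancel the terms of $D_{\mathfrak m}$ from both ends until only degree zero remains. The remaining projective has the same reduction as $P_{\mathfrak m}$. Thus $D_{\mathfrak m}\simeq P_{\mathfrak m}$.

As this holds for all $\mathfrak m$, the complex $D$ is homotopy equivalent to the projective module $H=H^0(D)$, and $H$ is locally isomorphic to $P$. Since $\operatorname{End}_A(P)=\Bbbk_0$, the $\Bbbk_0$-module $\mathcal L=\operatorname{Hom}_A(P,H)$ is invertible, and evaluation gives $\mathcal L\otimes_{\Bbbk_0}P\cong H$. The ring $\Bbbk_0$ is a unique factorization domain, so $\mathcal L$ is free. Hence $D\simeq P$.

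Proposition 3.2(3) now gives $C1_\lambda\cong1_\lambda$. Equivalently, $\Theta_{\mathbf w}1_\lambda\cong\Theta_{\mathbf w'}1_\lambda$ in $\widehat{\mathcal K}$. Each $\Theta_l$ is bounded below, so both sides have their terms in $\mathcal U$. The isomorphism is therefore an ordinary homotopy equivalence in $\mathcal U$.

Finally, let the Cartan matrix, ring and parameters be arbitrary, and suppose $s_is_j$ has finite order. The map $\mu\mapsto(\mu_i,\mu_j)$ identifies $\lambda+\mathbb Z\alpha_i+\mathbb Z\alpha_j$ with a coset of the root lattice in the rank two weight lattice. Specializing the parameters gives a 2-functor from the corresponding part of the 2-category in setting (Z) to $\mathcal U$. It preserves Rickard complexes and homotopy equivalences. ∎

## 10. Proofs of Theorems B and C

*Proof of Theorem B.* By (3.1) and Proposition 6.3, both $T_i$ and $T_i^{-1}$ send every $F_l$ into $K^b(\mathcal U)$. Explicitly, for $j\neq i$,
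$$T_i(F_j)\doteq M_{-a_{ij}},\qquad T_i^{-1}(F_j)\doteq M'_{-a_{ij}} .$$
By adjunction, they also send every $E_l$ into $K^b(\mathcal U)$. The 2-category $K^b(\mathcal U)$ is idempotent complete, and it is generated by these 1-morphisms under products, shifts, cones and summands. So $T_i$ restricts to an autoequivalence of it. The relation $\Theta_iX\simeq T_i(X)\Theta_i$ holds by definition, and the braid relations follow from Theorem A.

On integrable modules, Lusztig's automorphism $T'_{i,-1}$ is conjugation by the operator in (Q6) [Lu, §37.1]. So, for every word $X$, the classes $[T_iX]$ and $T'_{i,-1}[X]$ act in the same way on every $K_0(\mathcal V_N(\lambda))$. These actions are jointly faithful on $K_0(\mathcal U)$. Indeed, by Lemma 3.1(2), finitely many non-isomorphic indecomposables remain indecomposable and non-isomorphic in $\mathcal V_N$ for large $N$. Hence the two classes are equal. ∎

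*Proof of Theorem C.* (1) We use induction on the length of $w$. If $w\ne1$, choose $i$ with $ws_i<w$. Then $i\ne j$. Write $w=w'u$, where $u\in\langle s_i,s_j\rangle$ and $w'$ is minimal in its coset.

The roots $w'\alpha_i$ and $w'\alpha_j$ are positive, and $w'(u\alpha_j)$ is simple. So $u\alpha_j$ is a simple root $\alpha_l$. The element $us_j=s_lu$ then has reduced words ending in each of $s_i$ and $s_j$. It is therefore the longest element of a finite dihedral group. Proposition 7.3 gives $T_u(F_j)\doteq F_l$, and induction applies to $w'$.

(2) Write $\alpha_{l^*}=-w_0\alpha_l$. Apply (1) to $w_0s_l$, take adjoints, and use (3.1). This gives
$$\Theta_{w_0}F_l\doteq E_{l^*}\Theta_{w_0}[-1].$$
Let $M\neq0$ be highest, and let $P$ be an $F$-word such that $PM$ has weight $\mu$. Since $M$ has weight $\Lambda$, the word $P$ has $h=\operatorname{ht}(\Lambda-\mu)$ letters. By the displayed relation and Lemma 8.1, $\Theta_{w_0}(PM)$ has cohomology only in degree $h$. Now apply Lemma 8.2 to $\Theta_{w_0}[h]$. ∎
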